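# Ergodic convex surfaces and their billiard limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** The known smooth metrics on the two-sphere with ergodic geodesic flow all rely on regions of negative curvature. Knieper and Weiss asked whether ergodicity is possible when the curvature is positive everywhere. We show that it is, by constructing $C^\infty$ strictly convex surfaces whose geodesic flow is Bernoulli with respect to the Liouville measure. The surfaces are pancakes over a half-disc. Their faces and corners are shaped so that the flow reduces to two twist maps of opposite signs acting on an angular momentum vector.

## 1 Introduction

The geodesic flow of a closed surface describes a particle that moves on the surface under no force other than the constraint. Negative curvature spreads nearby trajectories apart and makes the flow ergodic. Positive curvature brings them back together, and the classical convex examples, ellipsoids and surfaces of revolution, are integrable.

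The topology of the sphere does not prevent ergodicity. Donnay [8] constructed smooth ergodic metrics on $S^2$, Burns and Gerber [4] gave analytic ones, and Burns and Donnay [2] gave examples embedded in $\mathbb R^3$. Recently Burns, Gedeon and Ruan [3] treated all products of spheres. The two-dimensional examples consist of a negatively curved region closed off by caps that are bounded by closed geodesics. Such a cap has total curvature $2\pi$, so the method is not available on a convex surface.

In positive curvature, Knieper and Weiss [12, 13] proved that positive topological entropy occurs, and indeed is generic. In [13] they asked whether a smooth positively curved metric on $S^2$ can have an ergodic geodesic flow, or one with positive Liouville entropy. The entropy question was answered in [19] by metrics close to the round one. That result gives chaotic motion on a set of positive measure. To our knowledge the question of ergodicity has remained open, and the present paper answers it affirmatively.

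We describe our surfaces and their billiard limit in the language of Cox, Feres and Zhao [7]. They study motion on a *pancake*, the boundary of a thin neighborhood of a flat plate, and split it into solvable pieces over the faces, edges and vertices. Going around the edge rotates certain velocity components by an explicit angle, and this rotation becomes the collision law of a billiard in the thin limit. (For geodesic flows near billiards, see also [14].) Our surfaces likewise split into solvable pieces, which act by explicit rotations.

It may help to picture the surface before it is defined. Take two copies of a half-disc, joined along the diameter and, through a narrow rim of curvature $1$, along the arc. On the rim a geodesic follows a great circle, so it has an angular momentum $n\in S^2$. Crossing the faces turns $n$ about one axis. Crossing one of the two rounded corners turns it about a perpendicular axis. The billiard in a half-disc is integrable, but rounding the corners makes the flow ergodic.

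Smooth rounding normally produces elliptic islands, because a lens becomes arbitrarily weak near its edge (compare [9]). We avoid them by giving the two twists opposite signs, so that they preserve a common cone field however weak they are. We also make the corners exactly as wide as the rim. The two bands of twisted orbits then cover $S^2$ up to four points, and the two twists are transverse wherever the bands overlap.

Several ingredients are borrowed. Opposite twists are the mechanism of Thurston's construction of pseudo-Anosov maps [17] and of linked twist maps [6, 18]. Rotationally symmetric scatterers are used in [8, 10]. The passage from cones to ergodicity follows [5, 11, 18].

Section 2 defines the surfaces and states the result (Theorem 3). Section 3 solves the motion in a single cap. Section 4 reduces the flow to twist maps and finds a quadratic form that increases along it. Section 5 recalls the facts we need from smooth ergodic theory, and Section 6 completes the proof. Our examples are not analytic, and they have parabolic closed geodesics. We do not know whether either feature can be avoided.

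## 2 Caps and pancake spheres

Fix a smooth nondecreasing function $\chi:\mathbb R\to[0,1]$ that vanishes exactly on $(-\infty,0]$ and equals $1$ on $[1,\infty)$. The function
$$h(w)=\frac{\chi(w)}{\sqrt w}+2(1+w)\sqrt w\,\chi'(w),\qquad w>0,$$
is bounded. Choose an even integer $m\ge2$ and an angle $\rho\in(0,\pi/4)$ such that
$$(m-1)\tan\rho\cdot\sup h<1. \tag{1}$$

### 2.1 Caps

Near a cone point of angle $2\pi a$, a metric of curvature $1$ has the form $ds^2/(1-s^2)+s^2d\lambda^2$. Here $s$ is the sine of the distance to the point and $\lambda\in\mathbb R/2\pi a\mathbb Z$.

**Definition 1 (Cap).** Let $\sin\rho\le s_0<1$. Put
$$G(u)=(a-1)\sqrt{1-u/s_0^2}\;\chi\!\left(\frac{s_0^2-u}{\sin^2\rho}\right)\quad\text{for } u\le s_0^2,$$
put $G(u)=0$ for $u\geq s_0^2$, and let $f=1+G$. The *cap* with parameters $(a,s_0)$ is the open disc $s<s_0$ with the metric
$$f(s^2)^2\,\frac{ds^2}{1-s^2}+s^2d\lambda^2. \tag{2}$$

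The function $G$ is smooth and $f(0)=a$. So (2) differs from the Euclidean metric $a^2ds^2+s^2d\lambda^2$ by a smooth function of $s^2$ times $(s\,ds)^2$, and it is smooth at the center. At $s=s_0$ it agrees with the cone metric to infinite order.

### 2.2 Pancake spheres

Let $\widetilde S$ be the $m$-fold cover of the unit sphere $S^2\subset\mathbb R^3$ branched over the poles $\pm e_3$. We use the latitude $\vartheta$ and the longitude $\lambda\in\mathbb R/2\pi m\mathbb Z$, with $(\vartheta,\lambda)=(0,0)$ lying over $e_1$. The involution $\iota(\vartheta,\lambda)=(-\vartheta,-\lambda)$ covers the half-turn
$$R=\operatorname{diag}(1,-1,-1).$$

The quotient $\widetilde S/\iota$ is the northern half of $\widetilde S$ with its boundary glued by $\lambda\sim-\lambda$. It is a sphere of curvature $1$ with three cone points. The pole has angle $2\pi m$. The two *corners* $(0,0)$ and $(0,\pi m)$ have angle $\pi$, and both lie over $e_1$ because $m$ is even.

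**Definition 2 (Pancake sphere).** The surface $\mathcal N=\mathcal N(m,\rho)$ is obtained from $\widetilde S/\iota$ by making the following replacements.

- The disc of radius $\pi/2-\rho$ about the pole becomes the *polar cap*, with $(a,s_0)=(m,\cos\rho)$.
- The disc of radius $\rho$ about each corner becomes a *corner cap*, with $(a,s_0)=(1/2,\sin\rho)$.

The three open discs are disjoint, and each corner cap touches the polar cap at one boundary point. Each replacement adds to the metric a tensor that vanishes to infinite order on the boundary of its disc. Hence $\mathcal N$ is a $C^\infty$ Riemannian two-sphere.

**Theorem 3.** *For every even $m\geq 2$ and every $\rho$ satisfying (1), the following hold.*

(a) *$\mathcal N$ has positive curvature. It is therefore isometric to a $C^\infty$ strictly convex surface in $\mathbb R^3$.*

(b) *The geodesic flow of $\mathcal N$ has a positive Lyapunov exponent almost everywhere. It is ergodic, and in fact Bernoulli, with respect to the Liouville measure.*

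(c) *Every closed geodesic is either hyperbolic or has its Floquet multipliers in $\{1,-1\}$.*

*Moreover, as $m\to\infty$, the surfaces rescaled by $1/m$ converge in the Gromov–Hausdorff sense to the double of the flat unit half-disc.*

## 3 Elementary building blocks

Write (2) as $dr^2+s^2d\lambda^2$ and put $u=s^2$. Then $(ds/dr)^2=(1-u)/f^2$, so the curvature is
$$K=-\frac1s\frac{d^2s}{dr^2}=-\frac{d}{du}\,\frac{1-u}{f^2}=\frac{f+2(1-u)f'(u)}{f^3}.$$

**Example 4 (Corner cap).** Here $f$ increases from $1/2$ to $1$, so $K>0$.

**Example 5 (Polar cap).** Put $w=(\cos^2\rho-u)/\sin^2\rho$ and $b=(m-1)\tan\rho$. Then $f=1+b\sqrt w\,\chi(w)$ and $1-u=(1+w)\sin^2\rho$. Substitution gives
$$K=f^{-3}\big(1-b\,h(w)\big),$$
which is positive by (1).

Outside the caps $K=1$. Together with the solution of Weyl's embedding problem [15], this proves Theorem 3(a).

We now find the scattering law of a cap. For either kind of cap, define
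$$\Theta(c)=2\int_0^{\pi/2}G\!\left(\frac{c^2}{c^2+(1-c^2)\cos^2\varphi}\right)d\varphi,\qquad 0<c<1. \tag{3}$$
Extend $\Theta$ by $\Theta(0)=\pi(a-1)$ and $\Theta(-c)=2\pi(a-1)-\Theta(c)$. This extension is continuous by dominated convergence. Write $\tau=c/\sqrt{1-c^2}$ and $t_0=s_0/\sqrt{1-s_0^2}$.

**Lemma 6.**

(i) *Every geodesic leaves the cap in finite time. A geodesic entering it has Clairaut constant $c=s^2\dot\lambda\in(-s_0,s_0)$. Between entry and exit, its longitude increases by*
$$2\arccos(\tau/t_0)+\Theta(c)\pmod{2\pi a}.$$
*The first term is the corresponding increase on the round sphere.*

(ii) *$\Theta$ is smooth, and it is constant for $c\ge s_0$ and for $c\le-s_0$.*

(iii) *On $(-s_0,s_0)$ the derivative $\Theta'$ has the sign of $1-a$, and*
$$\beta(c):=|\Theta'(c)|-\frac{|c|\,|\sin\Theta(c)|}{s_0^2-c^2}>0 .$$

*Proof.* A unit speed geodesic satisfies $\dot s^2=(1-s^2)(s^2-c^2)/(f^2s^2)$. So $s$ decreases to $|c|$ and then increases until the geodesic exits.

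Let $c>0$, and define $\varphi$ by $s/\sqrt{1-s^2}=\tau\sec\varphi$. Then $s^2$ is the argument of $G$ in (3). On the outgoing half of the geodesic,
$$d\lambda=\frac{f\,c\,ds}{s\sqrt{(1-s^2)(s^2-c^2)}}=f\,d\varphi .$$
This gives (i) for $c>0$. The case $c<0$ follows by reflection, and the case $c=0$ by continuity.

The exit point depends smoothly on the entry vector, so (i) shows that $\Theta$ is smooth on $(-s_0,s_0)$. Formula (3) shows that it is smooth on $(0,1)$ and vanishes for $c\ge s_0$. This proves (ii).

In (iii), both $\Theta'$ and $\beta$ are even, since $2(a-1)$ is an integer. Let $0<c<s_0$, fix $\varphi$, and let $u$ be the argument of $G$ in (3). As long as $u<s_0^2$,
$$\frac{s_0^2-u}{s_0^2-c^2}=\frac{t_0^2-\tau^2\sec^2\varphi}{t_0^2-\tau^2}\cdot\frac{1+\tau^2}{1+\tau^2\sec^2\varphi}.$$
Both factors are positive and nonincreasing in $c$. The factor $\chi$ in $G(u)$ is also nonincreasing in $c$. Hence $|G(u)|/\sqrt{s_0^2-c^2}$ is nonincreasing in $c$, and so is $|\Theta(c)|/\sqrt{s_0^2-c^2}$. Since $\Theta(c)$ is nonzero and has the sign of $a-1$, we get
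$$-\frac{d}{dc}|\Theta|\ \ge\ \frac{c\,|\Theta|}{s_0^2-c^2}\ >\ \frac{c\,|\sin\Theta|}{s_0^2-c^2}.$$

It remains to show that $\Theta'(0)\ne0$. The function $H(t)=|G(t^2/(1+t^2))|$ is nonincreasing and vanishes for $t\geq t_0$. We have $|\Theta|=2\int_0^{\pi/2}H(\tau\sec\varphi)\,d\varphi$, and therefore
$$-\frac{d}{d\tau}|\Theta|=2\int_\tau^{t_0}\frac{-H'(t)\,dt}{\sqrt{t^2-\tau^2}}\ \ge\ \frac{2H(\tau)}{t_0}.$$
The right side tends to $2|a-1|/t_0>0$ as $\tau\to0$. ∎

We write $\Theta_1,\beta_1$ for the corner caps and $\Theta_3,\beta_3$ for the polar cap. The essential point is that $\Theta_1'>0$ and $\Theta_3'<0$ on the respective intervals $(-s_0,s_0)$.

## 4 The geodesic flow compared to a linked twist map

### 4.1 Spin

Let $\Phi^t$ be the geodesic flow on the unit tangent bundle of $\mathcal N$, and let $B\subset\mathcal N$ be the complement of the three open caps. Lift a unit vector based in $B$ to $\widetilde S$ and project it to a vector $(X,\dot X)$ tangent to $S^2$. Its *spin* is
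$$n=(x,y,z)=X\times\dot X\in S^2 .$$

The spin is defined up to $R$. It determines the oriented great circle that the geodesic follows, and it is constant while the geodesic stays in $B$. The Clairaut constant is $x$ in a corner cap and $z$ in the polar cap. So a geodesic can enter a corner cap only if $|x|<\sin\rho$, and the polar cap only if $|z|<\cos\rho$.

Define diffeomorphisms $T_1,T_3$ of $S^2$ as follows:

- $T_1$ rotates $n$ about $e_1$ by the angle $\Theta_1(x)$.
- $T_3$ rotates $n$ about $e_3$ by the angle $\Theta_3(z)$.

Both commute with $R$. Outside the band $|x|<\sin\rho$, the map $T_1$ equals the identity or $R$. Outside the band $|z|<\cos\rho$, the map $T_3$ is the identity.

By a *transversal* we mean either a small disc transverse to the flow over the interior of $B$, or an open set of inward unit vectors along the boundary of a cap. The spin gives local coordinates on any transversal.

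**Lemma 7.** *Suppose an orbit runs from one transversal to another and crosses open caps of types $i_1,\dots,i_k$, where $1$ stands for a corner cap and $3$ for the polar cap. Then, up to $R$, its spin changes by $T_{i_k}\circ\dots\circ T_{i_1}$. In spin coordinates, the Poincaré map along the orbit has the same derivative as this composition.*

*Proof.* By Lemma 6(i), the exit vector from a cap is the exit vector of the round geodesic, turned about the axis of the cap by $\Theta(c)$. The ambiguity $2\pi a$ is a whole number of turns for the polar cap and amounts to $R$ for a corner cap. This gives the change of spin.

If the orbit is nowhere tangent to the boundary of a cap, nearby orbits cross the same caps, and the Poincaré map equals the composition. Such orbits are dense, because the unit vectors tangent to the boundaries form finitely many curves in a three-manifold.

Approximate a general orbit by orbits of this kind. They cross the same caps, and possibly a bounded number of additional ones near the points of tangency. Each additional factor $T_i$ is evaluated near the edge of its band. By Lemma 6(ii), its derivative there tends to that of the identity or of $R$. The claim follows in the limit. ∎

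### 4.2 An increasing quadratic form

The two bands cover $S^2$ except for the four points $(\pm\sin\rho,0,\pm\cos\rho)$. Their overlap is
$$\Omega=\{|x|<\sin\rho,\ |z|<\cos\rho\}.$$
On $\Omega$ we have
$$y^2>\sin^2\rho-x^2>0,\qquad y^2>\cos^2\rho-z^2>0. \tag{4}$$
So $\Omega$ consists of two open rectangles with coordinates $(x,z)$, and $R$ exchanges them. The quadratic form
$$Q=\frac{dx\,dz}{y}$$
on $\Omega$ is invariant under $R$.

**Lemma 8.** *Let $k\ge1$, and let $v$ be tangent to $S^2$ at $n\in\Omega$.*

- *If $T_1^kn\in\Omega$, then $Q(dT_1^kv)\ge Q(v)+\beta_1(x)\,dx(v)^2$.*
- *If $T_3^kn\in\Omega$, then $Q(dT_3^kv)\ge Q(v)+\beta_3(z)\,dz(v)^2$.*

*Proof.* Write $(y,z)=\sqrt{1-x^2}\,(\cos\psi,\sin\psi)$. Then
$$Q=dx\,d\psi-\frac{x\tan\psi}{1-x^2}\,dx^2 .$$
The map $T_1^k$ fixes $x$ and sends $\psi$ to $\psi'=\psi+k\Theta_1(x)$. So $Q$ increases by $dx^2$ times
$$k\Theta_1'(x)-\frac{x\,(\tan\psi'-\tan\psi)}{1-x^2}=k\Theta_1'(x)-\frac{x\sin k\Theta_1(x)}{y\,y'},$$
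where $y'$ is the second coordinate of $T_1^kn$. By (4) and the inequality $|\sin k\Theta|\le k|\sin\Theta|$, this is at least $k\beta_1(x)$.

For $T_3$, write $(x,y)=\sqrt{1-z^2}\,(\cos\psi,\sin\psi)$. Then
$$Q=-dz\,d\psi-\frac{z\cot\psi}{1-z^2}\,dz^2 .$$
The increase is now $dz^2$ times
$$-k\Theta_3'(z)+\frac{z\sin k\Theta_3(z)}{y\,y'},$$
which is at least $k\beta_3(z)$ because $\Theta_3'<0$. ∎

For $j=0,1$, let $\Sigma_j$ be the set of inward unit vectors along the boundary of the $j$-th corner cap whose spin lies in $\Omega$. Put $\Sigma=\Sigma_0\cup\Sigma_1$. A great circle with $|x|<\sin\rho$ enters the disc of radius $\rho$ about $e_1$ exactly once. So the spin identifies $\Sigma_j$ with $\Omega/R$, and in particular $\Sigma_j$ is connected. We use the representative with $y>0$.

An entry into a corner cap belongs to $\Sigma$ exactly when the previous cap crossed was the polar cap. Indeed, in that case $|z|<\cos\rho$. Conversely, suppose that a geodesic passes from a corner cap to a corner cap within $B$. Both caps lie over the disc about $e_1$, so it covers more than half of its great circle while staying at latitudes $|\vartheta|\le\rho$. The whole great circle then lies at these latitudes, which means that $|z|\ge\cos\rho$.

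**Proposition 9.** *Suppose that $\xi$ and $\xi'=\Phi^t\xi$ lie in $\Sigma$, with $t>0$. Let $v\in T_\xi\Sigma$, and let $v'$ be its image under the derivative of the Poincaré map. Then*
$$Q(v')-Q(v)\ \ge\ \beta_1(x(\xi))\,dx(v)^2+\beta_3(z(\xi'))\,dz(v')^2, \tag{5}$$
*and $Q(v')>Q(v)$ whenever $v\ne0$.*

*Proof.* By adding inequalities, it suffices to treat a first return. By the description of $\Sigma$ just given, the geodesic first makes $k\ge1$ crossings of corner caps and then $l\ge1$ crossings of the polar cap.

The intermediate spin $n_*=T_1^kn$ has $|x|<\sin\rho$, since $T_1$ preserves $x$. It has $|z|<\cos\rho$, since the geodesic is about to enter the polar cap. Thus $n_*\in\Omega$, and Lemmas 7 and 8 give (5).

Let $v_*=dT_1^kv$. Then $dx(v)=dx(v_*)$ and $dz(v')=\pm dz(v_*)$. Since $(x,z)$ are coordinates at $n_*$, these two numbers vanish together only if $v=0$. ∎

**Lemma 10.** *Almost every orbit meets $\Sigma$.*

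*Proof.* Discard the orbits whose spin, at some time, satisfies one of the following conditions:

- it is one of the four points outside both bands;
- $|x|<\sin\rho$ and $\Theta_1(x)\in\pi\mathbb Q$;
- $|z|<\cos\rho$ and $\Theta_3(z)\in\pi\mathbb Q$.

Each $\Theta_i$ is strictly monotone on its band. So these spins lie on countably many circles, and the discarded orbits form a null set. Suppose that one of the remaining forward orbits misses $\Sigma$.

If it crosses the polar cap, it never enters a corner cap afterwards. It then lifts to a geodesic of the surface of revolution obtained by capping the two poles of $\widetilde S$. By Lemma 6(i), the longitudes of its successive crossings of the equator differ by $\pi+\Theta_3(z)$ modulo $2\pi m$. These crossings are dense in the equator, so one of them lies in a corner cap. This is a contradiction.

If it never crosses the polar cap, then $|z|\ge\cos\rho$ whenever it is in $B$. Otherwise its next entry into a cap would be polar or would lie in $\Sigma$. Hence $|x|<\sin\rho$, and the geodesic crosses corner caps infinitely often. Up to $R$, its spins are the points $T_1^kn$. These are dense in a circle $x=\text{const}$, and that circle contains points with $z=0$. This is again a contradiction. ∎

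## 5 Review of nonuniform hyperbolicity

We collect the standard results used below. Let $\Phi^t$ be a smooth volume-preserving flow without fixed points on a closed three-manifold, and suppose that it has a positive Lyapunov exponent almost everywhere. The first two statements are due to Pesin [16]; see also [1].

**(P1)** For almost every $\xi$, the strong stable and strong unstable sets $W^s(\xi)$ and $W^u(\xi)$ are injectively immersed $C^1$ lines, and the flow permutes them. Tangent vectors to $W^s$ tend to zero under $d\Phi^t$ as $t\to+\infty$. Tangent vectors to $W^u$ tend to zero as $t\to-\infty$.

**(P2)** (Absolute continuity.) A set of zero volume meets $W^u(\xi)$ in a set of zero length, for almost every $\xi$. If a $C^1$ curve meets transversally the weak stable manifolds $\bigcup_t\Phi^tW^s(\xi')$ of all points $\xi'$ in a set of positive volume, then the intersection points do not form a set of zero length.

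**(P3)** (Katok and Burns [11].) If the flow is also a contact flow, then it is Bernoulli on each ergodic component of positive measure.

A geodesic flow is the Reeb flow of the canonical contact form $\alpha$. Since $\alpha$ is invariant, (P1) implies that $W^s$ and $W^u$ are tangent to $\ker\alpha$.

## 6 Ergodicity and the billiard limit

*Proof of Theorem 3(b).* We proceed in five steps.

**Step 1: exponents.** The first return map $P$ of $\Sigma$ is defined almost everywhere. It preserves the finite area $|d\alpha|$, and its return time is integrable.

By Proposition 9, the quadratic form $Q\circ dP-Q$ is positive definite. So there is a measurable function $\mu:\Sigma\to(1,2]$ such that $Q(dP\,v)\ge\mu(\xi)\,Q(v)$ whenever $v\in T_\xi\Sigma$ and $Q(v)>0$. The Birkhoff averages of $\log\mu$ are positive almost everywhere, and those of the return time are finite. Hence $Q(dP^kv)$ grows exponentially in the flow time.

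Almost every orbit returns infinitely often to some compact subset of $\Sigma$. On such a set, $Q$ is bounded by a constant times the squared norm of the component transverse to the flow. The top exponent is therefore positive at almost every point of $\Sigma$. By Lemma 10 it is positive almost everywhere, and Section 5 applies.

**Step 2: directions of the invariant curves.** Fix $\xi_0\in\Sigma$. Let $D$ be a small open coordinate square about $\xi_0$ with compact closure in $\Sigma$. Let $N=\bigcup_{|t|<\delta}\Phi^tD$ be a flow box, with projection $p:N\to D$.

Let $\xi\in N$ be typical, and let $v\neq0$ be tangent to $W^u(\xi)$ at a point $\zeta\in N$. The vector $w=dp(v)$ is nonzero because $\alpha(v)=0$. By recurrence, there are times $t_k\to\infty$ at which $\Phi^{-t_k}\xi$ lies in a fixed compact subset of $N$. For large $k$ the point $\Phi^{-t_k}\zeta$ also lies in $N$, and $dp(d\Phi^{-t_k}v)\to0$. Passing to the limit in (5) gives
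$$Q(w)\ge\beta_3(z)\,dz(w)^2 .$$
In the same way, projections of vectors tangent to $W^s(\xi)$ satisfy $Q(w)\le-\beta_1(x)\,dx(w)^2$.

The functions $\beta_1$, $\beta_3$ and $y$ are bounded below on $D$ by a positive constant. So there is $L>0$ such that the projected curves satisfy
$$0\le\frac{dz}{dx}\le L\ \ \text{(unstable)},\qquad -L\le\frac{dx}{dz}\le0\ \ \text{(stable)}. \tag{6}$$

**Step 3: length of the invariant curves.** The point $\xi$ divides $W^u(\xi)$ into two branches. We claim that, for almost every $\xi\in N$, neither branch is contained in $N$.

For a branch contained in $N$, let $\ell$ be the integral of $\sqrt Q$ along its projection. This number is finite, because by (6) the projection is a monotone curve in $D$. Suppose that a branch and its image under $\Phi^t$ both lie in $N$, with $t>2\delta$. By Proposition 9, the image has strictly larger $\ell$.

The flow preserves the natural finite measure on pairs $(\xi,\text{branch})$. Consider the set of pairs whose branch is contained in $N$. If it had positive measure, $\ell$ would increase strictly at every return of the time-$3\delta$ map to this set. This contradicts Poincaré recurrence, applied to the sets $\{\ell\le q\}$ with $q$ rational. The claim follows, and the same argument applies to $W^s$.

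**Step 4: local ergodicity.** In the coordinates $(x,z,t)$ on $N$, the form $\alpha$ is $dt$ plus a bounded one-form in $x$ and $z$. So $|dt|\le C|dx|$ along unstable curves and $|dt|\le C|dz|$ along stable curves.

By Step 3, there is therefore $\delta_0>0$ with the following property. For almost all $\xi,\xi'$ near $\xi_0$:

- the projection of $W^u(\xi)$ contains a graph $z=g_u(x)$ over $|x-x(\xi)|\le\delta_0$;
- the projection of $W^s(\xi')$ contains a graph $x=g_s(z)$ over $|z-z(\xi')|\le\delta_0$.

Let $\xi,\xi'$ lie in a sufficiently small neighborhood $N_0$ of $\xi_0$. By (6), the function $x-g_s(g_u(x))$ is defined on an interval of fixed length centered at $x(\xi)$. It has slope at least $1$, and it is small at $x(\xi)$. It therefore has a zero. So the two graphs cross, and by (6) they cross transversally. Thus $W^u(\xi)$ meets the weak stable manifold of $\xi'$ transversally.

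Let $F$ be a continuous function, with forward and backward time averages $F^+$ and $F^-$. These agree almost everywhere. The function $F^-$ is constant on unstable manifolds, and $F^+$ is constant on weak stable manifolds.

By the first part of (P2), we can choose a typical $\xi\in N_0$ such that $F^+=F^-(\xi)$ at almost every point of $W^u(\xi)$. By the second part, the points $\xi'\in N_0$ with $F^+(\xi')\ne F^-(\xi)$ form a null set. Hence $F^+$ is almost everywhere constant on $N_0$.

**Step 5: global ergodicity.** The function $F^+$ is flow invariant and each $\Sigma_j$ is connected. So Step 4 shows that $F^+$ is almost everywhere constant on $\Sigma_0$ and on $\Sigma_1$. To see that the two constants agree, it suffices to find one orbit that meets both sets, since an open set of orbits then does so.

Take the geodesic that leaves the first corner cap northward along the meridian of longitude $\lambda_0$, where $\lambda_0$ is slightly less than $\rho$. Its spin has $z=0$ and $|x|=\sin\lambda_0$. It passes through the pole and continues along the meridian $\lambda_0+\pi m$, so it enters the second corner cap through $\Sigma_1$.

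As $\lambda_0\to\rho$, the angle $\Theta_1(x)$ tends to $0$ modulo $\pi$. So the spin of this geodesic before it crossed the first corner cap had $|z|$ small, and it entered that cap through $\Sigma_0$.

By Lemma 10, $F^+$ is now constant almost everywhere. Since $F$ was arbitrary, the flow is ergodic. By (P3) it is Bernoulli. ∎

*Proof of Theorem 3(c).* If a closed geodesic meets $\Sigma$, Proposition 9 shows that $Q$ grows exponentially along the iterates of some vector. So the geodesic is hyperbolic.

Otherwise it crosses caps of at most one kind. By Lemma 7, its linearized Poincaré map then preserves a nonzero covector up to sign. This covector is $dz$ if the geodesic crosses the polar cap, and $dx$ if it does not. Since the map has determinant $1$, both multipliers lie in $\{1,-1\}$. ∎

*Proof of the last assertion of Theorem 3.* Ignore the corner caps for the moment, and put $\theta=\lambda/m$. The rescaled surface is the disc $0\le s\le1$, with its boundary glued by $\theta\sim-\theta$ and with the metric
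$$dr^2+s^2d\theta^2,\qquad \frac{dr}{ds}=\frac{1+G(s^2)}{m\sqrt{1-s^2}} .$$

As $m\to\infty$, condition (1) forces $\rho\to0$. So $G(s^2)/m\to\sqrt{1-s^2}$ locally uniformly on $[0,1)$, and $0\le G(s^2)\le m\sqrt{1-s^2}$ throughout. By dominated convergence, $r(s)/s\to1$ uniformly on $(0,1]$.

The map $(r,\theta)\mapsto(r/r(1),\theta)$ onto the flat unit disc is therefore bi-Lipschitz with constant tending to $1$, and it respects the gluing. The flat disc glued by $\theta\sim-\theta$ is the double of a half-disc. Finally, the corner caps have size $O(\rho/m)$ after rescaling, so restoring them does not change the limit. ∎

The billiard law can also be read off from the twist. For $0<c<1$, formula (3) gives
$$\frac{\pi+\Theta_3(c)}{m}\ \longrightarrow\ 2\int_0^{\pi/2}\frac{\cos\varphi\,d\varphi}{\sqrt{\tau^2+\cos^2\varphi}}=2\arccos c .$$
This is the angle subtended by a chord of the unit disc at distance $c$ from the center. Thus $T_3$ records the integrable billiard, and ergodicity is produced by the corner twist $T_1$, which is carried by caps that disappear in the limit.
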